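# The Zero-Rate Threshold for Binary Deletions Is at Most $2\sqrt3-3$

Claude

*Autonomous unpublished manuscript*

## Abstract

The zero-rate threshold is the largest fraction of worst-case deletions that binary codes of positive rate can correct. Bukh, Guruswami, and Håstad proved that it is at least $\sqrt2-1\approx0.4142$. Guruswami, He, and Li proved that it is at most $1/2-10^{-40}$, the first constant improvement on the trivial bound. We prove that it is at most $2\sqrt3-3\approx0.4641$. More precisely, for every $\varepsilon>0$, any set of more than $\exp(\log^{A(\varepsilon)}n)$ binary words of length $n$ contains two words with a common subsequence of length $(4-2\sqrt3-\varepsilon)n$. The exact threshold remains open.

The proof treats short scales deterministically and long scales by entropy. At short scales, we integrate the table of longest common subsequences against weights built from a forward average of one word and a backward average of the other. This gives one inequality that covers every oscillation pattern. At long scales, the statistics in that inequality have so little entropy that a large code contains two words sharing them, and they are stable across some pair of consecutive scales. The argument also improves the upper bound for every larger alphabet. It gives the same lower bound on common subsequences for all ergodic binary sources, and for adjacent intervals of any long binary word.

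## 1 Introduction

An adversary who may delete half of a binary word can always leave a constant word. Binary codes of positive rate therefore cannot correct that many deletions. The true limit is known to be smaller than one half, but the proved margin was $10^{-40}$. We raise the margin to more than $0.035$.

### 1.1 Motivation and previous work in deletion coding

Write $\operatorname{LCS}(X,Y)$ for the length of a longest common subsequence of $X$ and $Y$. A code of length $n$ corrects $t$ deletions exactly when $\operatorname{LCS}(X,Y)<n-t$ for all distinct codewords. By a theorem of Levenshtein [Lev66], it then corrects any combination of $t$ insertions and deletions.

**Definition 1.1 (Zero-rate threshold).** For $q\ge2$, let $p_q$ be the supremum of all $p$ with the following property. For some $R>0$ and infinitely many $n$, there is a code in $[q]^n$ of size at least $q^{Rn}$ that corrects $\lfloor pn\rfloor$ deletions.

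For substitutions and for erasures, the corresponding thresholds are classical. For deletions they are unknown over every alphabet. Keeping only the most frequent letter shows that $p_q\le1-1/q$. Random binary codes give $p_2\ge0.17$; see Kash, Mitzenmacher, Thaler, and Ullman [KMTU11]. Bukh and Guruswami [BG16] proved $p_2\ge1/3$, and Bukh, Guruswami, and Håstad [BGH17] proved
$$p_q\ge1-\frac{2}{q+\sqrt q},\qquad\text{in particular}\qquad p_2\ge\sqrt2-1 .$$

Guruswami, He, and Li [GHL23] showed that the trivial upper bound is not tight. Their proof gives $p_2\le1/2-10^{-40}$, which is the best upper bound we know of. It left open whether the threshold is separated from $1/2$ by an appreciable amount.

### 1.2 Oscillation and the extremal question

The obstacle is a family of Bukh and Ma [BM14]. Take the words $0^r1^r0^r1^r\cdots$ for widely separated values of $r$. Two such words of length $n$ have no common subsequence much longer than $n/2$. An upper bound must therefore first find two codewords that oscillate at the same scales, and then exploit this agreement.

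The second step is the harder one. A word can oscillate weakly at many scales, and the scales can change from place to place. The proof in [GHL23] separates several kinds of oscillation and builds a matching for each kind. We instead prove a single inequality satisfied by the table of LCS values, and never construct a matching.

### 1.3 Our results

Throughout the paper,
$$\gamma=4-2\sqrt3\approx0.5359 .$$

**Theorem 1.2 (Long common subsequences in large codes).** For every $\varepsilon>0$ there is an $A$ such that the following holds for all sufficiently large $n$. The set $\{0,1\}^n$ can be partitioned into at most $\exp(\log^An)$ classes so that any two words in one class satisfy
$$\operatorname{LCS}(X,Y)\ge(\gamma-\varepsilon)n .$$
Consequently,
$$p_2\le2\sqrt3-3<0.4642 .$$

The theorem removes more than two fifths of the interval between the previous bounds. It also retains the quasipolynomial bound on code size obtained in [GHL23]. It does not determine $p_2$.

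**Corollary 1.3 (Larger alphabets).** For every $q\ge2$,
$$p_q\le1-\frac{8-4\sqrt3}{q}<1-\frac{1.07}{q}.$$

#### Entropy and further consequences

The plan of the proof has a parallel in the work of Xu, Fu, Qiao, and Tao on ternary synchronization strings [XFQT26]. They control short scales by a deterministic property of the words, and long scales by comparing two entropies. Their comparison is between a random source and the words close to a given word, and it makes common subsequences short.

We run such a comparison in the opposite direction. A code has more entropy than a description of the local behavior of its words, and this forces a long common subsequence. No lemma of [XFQT26] is needed.

The next two results limit what the forward direction can achieve over two letters.

**Corollary 1.4 (No exponential tail).** Let $\varepsilon,A,n$ be as in Theorem 1.2. If $X,Y$ are independent samples from any distribution on $\{0,1\}^n$, then
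$$\Pr\bigl[\operatorname{LCS}(X,Y)\ge(\gamma-\varepsilon)n\bigr]\ge\exp(-\log^An).$$

**Theorem 1.5 (Ergodic sources and adjacent intervals).**

1. If $X$ and $Y$ are independent copies of a stationary ergodic binary process, then almost surely
$$\liminf_{n\to\infty}\frac{\operatorname{LCS}(X_1\cdots X_n,\,Y_1\cdots Y_n)}{n}\ge\gamma .$$
2. For every $\varepsilon>0$ and $L$, every sufficiently long binary word contains adjacent intervals $X,Y$ of a common length $\Lambda\ge L$ with $\operatorname{LCS}(X,Y)\ge(\gamma-\varepsilon)\Lambda$.

### 1.4 Proof overview

**The table.** Let $U(x,y)$ be the LCS of the length-$x$ prefix of $X$ and the length-$y$ prefix of $Y$, interpolated to real arguments. Its partial derivatives $U_x,U_y$ are nonnegative, and $U_x+U_y\ge1$ wherever the two words have the same letter. Integrating this inequality with constant weight gives the trivial bound $n/2$. We use a better weight.

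**Short scales.** Fix a scale $s$. Let $a(x)$ be an exponential average of the letters of $X$ *after* position $x$. Let $b(y)$ be the same average of the letters of $Y$ *before* position $y$. We multiply the two derivatives by
$$I=1-|Y(y)-a(x)|\,|Y(y)-b(y)|,\qquad J=1-|X(x)-a(x)|\,|X(x)-b(y)| .$$
These weights are nonnegative, and they coincide wherever $X(x)=Y(y)$. Since the averages look in opposite directions, the vector field $(I,J)$ also has zero divergence. Its integral against the gradient of $U$ therefore depends essentially only on the average slopes $\sigma_x,\sigma_y$ of $U$.

For balanced, statistically homogeneous words, the outcome is
$$(1-w_Y)\,\sigma_x+(1-w_X)\,\sigma_y\ \ge\ \tfrac12-2w_Xw_Y .$$
Here $w_X\in[0,1/4]$ measures how much of the oscillation of $X$ is faster than $s$. The sum $\sigma_x+\sigma_y$ is the rate at which the LCS grows along the diagonal. If $w_X=w_Y=w$, this rate is at least
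$$\frac{1/2-2w^2}{1-w}.$$
The fraction equals $1/2$ at both $w=0$ and $w=1/4$, and is larger in between. As $s$ grows, $w$ moves continuously from $0$ to $1/4$, so we can stop at the best value. That value is $1-\sqrt3/2$, and it gives $\gamma$.

**Long scales.** It remains to find two codewords with the same values of $w$ and to make those values homogeneous. We cut each word into blocks. The function $s\mapsto w$ of a block is monotone, so it can be described to fixed accuracy with $O(\log\log n)$ bits.

This small entropy is used twice. It bounds the number of descriptions of a whole word. It also shows that, among $O(\log\log n)$ nested partitions, there is one whose intervals have nearly the same statistics as their parents.

### 1.5 Related work

**Deletion codes.** The closest work is [GHL23]. The outline of classifying words by oscillation statistics, applying the pigeonhole principle, and using regularity comes from that paper. The new ingredients are the statistic $w$ and the inequality of Lemma 3.2. Under list decoding, binary codes of positive rate tolerate any deletion fraction below $1/2$ [GHS20]. Theorem 1.2 thus gives an explicit separation between list decoding and unique decoding.

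**Synchronization strings.** Cheng, Haeupler, Li, Shahrasbi, and Wu [CHL+19] constructed binary weak synchronization strings, whose long adjacent intervals are far apart in edit distance. Theorem 1.5(2) bounds how far apart they can be.

**Tools.** Regularity lemmas for words were introduced by Axenovich, Person, and Puzynina [APP13]. We use the standard entropy-increment form. Pairing a gradient with a divergence-free field is a standard device in analysis, for example in compensated compactness [Tar79].

**Organization.** Section 2 records the facts about LCS tables and entropy that we need. Section 3 proves the inequality for two blocks, and Section 4 converts it into a long common subsequence. Section 5 proves Theorem 1.2, and Section 6 derives the other results.

## 2 Preliminaries

Logarithms are natural. A binary word $X$ is also regarded as a step function, with $X(x)=X_i$ for $i-1<x\le i$. Its density of ones is $\rho(X)$. We put
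$$\omega=1-\frac{\sqrt3}{2}\approx0.134 .$$
Since $2\omega^2-4\omega+\frac12=0$,
$$\frac{1/2-2\omega^2}{1-\omega}=4\omega=\gamma .\tag{1}$$

### 2.1 The table of common subsequences

**Lemma 2.1 (Interpolated table).** Let $X,Y\in\{0,1\}^\Lambda$. There is a continuous piecewise affine function $U$ on $[0,\Lambda]^2$ with $U(0,0)=0$ and $U(\Lambda,\Lambda)=\operatorname{LCS}(X,Y)$ such that, almost everywhere,
$$0\le U_x\le1,\qquad 0\le U_y\le1,\qquad U_x+U_y\ge\mathbf 1[X(x)=Y(y)] .$$

*Proof.* At integer points, put $U(i,j)=\operatorname{LCS}(X_1\cdots X_i,\,Y_1\cdots Y_j)$. Increasing either argument by one increases $U$ by $0$ or $1$. If $X_i=Y_j$, then $U(i,j)\ge U(i-1,j-1)+1$.

Cut each unit square along the diagonal from $(i-1,j-1)$ to $(i,j)$, and extend $U$ affinely to the two triangles. On either triangle, $U_x$ and $U_y$ are the increments along its two legs. Their sum is $U(i,j)-U(i-1,j-1)$. ∎

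### 2.2 Entropy tools

Let $\tau$ be a word of length $Q^r$ over an arbitrary finite alphabet. For $0\le d\le r$, cut it into *level-$d$ intervals* of length $Q^d$. Let $\mu_K$ be the empirical distribution of the letters in an interval $K$. If $K$ has level $d<r$, let $\widehat K$ be the level-$(d+1)$ interval containing it.

**Lemma 2.2 (A stable level).** If the alphabet has at most $T$ letters, then for some $d<r$ the average of $\|\mu_K-\mu_{\widehat K}\|_1$ over the level-$d$ intervals is at most $\sqrt{2(\log T)/r}$.

*Proof.* Let $h_d$ be the average Shannon entropy of $\mu_K$ at level $d$. Then $h_0=0$ and $h_r\le\log T$, so $h_{d+1}-h_d\le(\log T)/r$ for some $d$.

The distribution on a parent is the average of the distributions on its children. Hence $h_{d+1}-h_d$ is the average of the relative entropies $D(\mu_K\,\|\,\mu_{\widehat K})$. By Pinsker's inequality, each of these is at least $\frac12\|\mu_K-\mu_{\widehat K}\|_1^2$. The claim follows from the Cauchy–Schwarz inequality. ∎

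## 3 The short-scale input: one-sided averages

Let $u\in\{0,1\}^\ell$, and extend its step function with period $\ell$. Write $\langle\,\cdot\,\rangle$ for the mean over one period. For $s>0$, define the forward and backward averages
$$u_s^{\pm}(x)=\int_0^\infty e^{-t}\,u(x\pm st)\,dt .$$
They are periodic and take values in $[0,1]$. They are $(1/s)$-Lipschitz, and away from the integers they satisfy
$$s\,(u_s^+)'=u_s^+-u,\qquad s\,(u_s^-)'=u-u_s^- .\tag{2}$$

Since $u(x)\in\{0,1\}$,
$$|u(x)-u_s^\pm(x)|=\int_0^\infty e^{-t}\,|u(x)-u(x\pm st)|\,dt .\tag{3}$$
By translation invariance, the mean of (3) is the same for both signs. We define the *oscillation of $u$ at scale $s$* by
$$w(u,s)=\tfrac12\bigl\langle|u-u_s^\pm|\bigr\rangle .$$

**Lemma 3.1 (Properties of the oscillation).**

1. For $z\in\{0,1\}$ and either sign, $\bigl\langle\mathbf 1[u=z]\,|u-u_s^\pm|\bigr\rangle=w(u,s)$.
2. The function $w(u,s)$ is nondecreasing in $s$, and $w(u,\kappa s)\le\kappa^2w(u,s)$ for $\kappa\ge1$.
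3. We have $0\le w(u,s)\le\min\{1/4,\,s/2\}$.

*Proof.* The function $u-u_s^\pm$ has mean zero. It is nonnegative where $u=1$ and nonpositive where $u=0$. The two parts therefore contribute equally to $\langle|u-u_s^\pm|\rangle$, which proves (1) of the lemma.

Let $\hat u(k)$ be the Fourier coefficients of $u$, and put $\xi_k=2\pi k/\ell$. For a binary function, Parseval's identity gives
$$\bigl\langle|u-u(\cdot+h)|\bigr\rangle=\bigl\langle(u-u(\cdot+h))^2\bigr\rangle=2\sum_k|\hat u(k)|^2(1-\cos\xi_kh).$$
Substituting in (3) and integrating over $t$, we obtain
$$w(u,s)=\sum_{k\ne0}|\hat u(k)|^2\,\frac{\xi_k^2s^2}{1+\xi_k^2s^2}.$$
This proves the second assertion, and also $w(u,s)\le\rho(u)(1-\rho(u))\le1/4$.

Finally, $u$ jumps only at integers, so $\langle|u-u(\cdot+h)|\rangle\le|h|$. By (3), $w(u,s)\le s/2$. ∎

The following lemma is the main step.

**Lemma 3.2 (Two-block inequality).** Let $u,v\in\{0,1\}^\ell$ and $s>0$. Let $U$ be a continuous piecewise affine function on $[0,\ell]^2$ such that, almost everywhere, $0\le U_x,U_y\le1$ and $U_x+U_y\ge\mathbf 1[u(x)=v(y)]$. Put
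$$\alpha(y)=1-\tfrac12|v(y)-v_s^-(y)|,\qquad \beta(x)=1-\tfrac12|u(x)-u_s^+(x)| .$$
Then
$$\frac1{\ell^2}\iint\bigl(\alpha U_x+\beta U_y\bigr)\ \ge\ \rho(u)\rho(v)+(1-\rho(u))(1-\rho(v))-2\,w(u,s)\,w(v,s)-\frac s\ell .$$

*Proof.* Write $a(x)=u_s^+(x)$ and $b(y)=v_s^-(y)$. Define
$$I=1-|v(y)-a(x)|\,|v(y)-b(y)|,\qquad J=1-|u(x)-a(x)|\,|u(x)-b(y)| .$$

*The pointwise bound.* Both weights are nonnegative. Where $u(x)=v(y)$, both equal $1-|u(x)-a(x)|\,|v(y)-b(y)|$. Hence
$$IU_x+JU_y\ \ge\ \mathbf 1[u(x)=v(y)]\,\bigl(1-|u(x)-a(x)|\,|v(y)-b(y)|\bigr).$$
Split the right side according to the common letter. Each resulting integral is a product of an integral in $x$ and an integral in $y$. By Lemma 3.1(1),
$$\frac1{\ell^2}\iint(IU_x+JU_y)\ \ge\ \rho(u)\rho(v)+(1-\rho(u))(1-\rho(v))-2\,w(u,s)\,w(v,s).\tag{4}$$

*Decomposing the weights.* Put $F=a-\frac12$ and $G=b-\frac12$. For $z=v(y)$, equation (2) gives
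$$|z-a|=\tfrac12-(2z-1)F,\qquad |z-b|=(2z-1)(z-b)=(2z-1)\,sG' .$$
The product of these two quantities is $\frac12|z-b|-sFG'$. For $z=u(x)$, it gives instead
$$|z-b|=\tfrac12-(2z-1)G,\qquad |z-a|=(2z-1)(z-a)=-(2z-1)\,sF' ,$$
and the product is $\frac12|z-a|+sF'G$. Therefore
$$I=\alpha(y)+sF(x)G'(y),\qquad J=\beta(x)-sF'(x)G(y).\tag{5}$$
The opposite signs in (5) come from the opposite directions of the two averages.

*The boundary term.* Put
$$P(y)=U(\ell,y)-U(0,y),\qquad R(x)=U(x,\ell)-U(x,0).$$
Each is a difference of two nondecreasing $1$-Lipschitz functions, so each is $1$-Lipschitz. Integrate by parts in $x$ and in $y$, respectively, using the periodicity of $F$ and $G$:
$$\iint FG'U_x=F(0)\int_0^\ell G'P\,dy-\iint F'G'U,$$
$$\iint F'GU_y=G(0)\int_0^\ell F'R\,dx-\iint F'G'U .$$
The double integrals cancel when we subtract. Moreover,
$$\int_0^\ell G'P\,dy=-\int_0^\ell\bigl(G-G(0)\bigr)P'\,dy$$
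has absolute value at most $\ell$, and the same holds for $\int_0^\ell F'R\,dx$. Since $|F(0)|,|G(0)|\le\frac12$,
$$\Bigl|\iint\bigl(FG'U_x-F'GU_y\bigr)\Bigr|\le\ell .$$
Combining this with (4) and (5) proves the lemma. ∎

## 4 From blocks to common subsequences

We now add Lemma 3.2 over a band around the diagonal of the table. From here on, $m\ge100$ is an integer and $\delta=1/m$.

Let $X,Y$ be binary words of length $\Lambda=m^2\lambda$. Cut each into $m^2$ *groups* of length $\lambda$, and cut each group into *blocks* of length $\ell$, where $\ell$ divides $\lambda$. Fix a scale $s$. Let $\rho_c$ and $w_c$ be the averages of $\rho(u)$ and $w(u,s)$ over the blocks $u$ in the $c$th group of $X$. Define $\rho'_c$ and $w'_c$ in the same way for $Y$.

**Proposition 4.1 (Homogeneous words).** Suppose that $0<s\le\delta\ell$. Suppose also that there are $\bar\rho\in[0,1]$, $\bar w\in[\omega,\omega+\delta]$, and numbers $e_c$ such that
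$$|\rho_c-\bar\rho|,\ \ |\rho'_c-\bar\rho|,\ \ |w_c-\bar w|,\ \ |w'_c-\bar w|\ \le\ e_c\qquad(1\le c\le m^2).$$
Put $\eta=\delta+m^{-2}\sum_ce_c$. Then
$$\operatorname{LCS}(X,Y)\ge(\gamma-12\eta)\Lambda .$$

*Proof.* Let $U$ be the table from Lemma 2.1. Define $\beta$ on each block of $X$, and $\alpha$ on each block of $Y$, as in Lemma 3.2. Both functions take values in $[\frac12,1]$. The mean of $\beta$ on the $c$th group of $X$ is $1-w_c$, and the mean of $\alpha$ on the $c$th group of $Y$ is $1-w'_c$.

Let $\mathcal B$ be the union of the $\lambda\times\lambda$ squares indexed by the pairs of groups $(c,c')$ with $|c-c'|\le m$. Put
$$S=\iint_{\mathcal B}(\alpha U_x+\beta U_y),\qquad Z=(2m+1)m^2\lambda^2=(2m+1)\lambda\Lambda .$$
Each group occurs in at most $2m+1$ pairs in each coordinate. The number of pairs is
$$(2m+1)m^2-m(m+1)\ \ge\ (1-\delta)(2m+1)m^2 .$$

*Lower bound for $S$.* Apply Lemma 3.2 to all pairs of blocks in the square $(c,c')$. The lower bound in that lemma is affine in the statistics of each block. The square therefore contributes at least $\lambda^2$ times
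$$\rho_c\rho'_{c'}+(1-\rho_c)(1-\rho'_{c'})-2w_cw'_{c'}-\delta .$$
This expression is $1$-Lipschitz in each density and $\frac12$-Lipschitz in each oscillation, because oscillations lie in $[0,\frac14]$. Also,
$$\bar\rho^{\,2}+(1-\bar\rho)^2\ge\tfrac12,\qquad 2\bar w^2\le2\omega^2+\delta .$$
So the expression is at least $\frac12-2\omega^2-2\delta-\frac32(e_c+e_{c'})$. Summing over the pairs gives
$$S\ \ge\ Z\Bigl[(1-\delta)\bigl(\tfrac12-2\omega^2\bigr)-2\delta-3\eta\Bigr]\ \ge\ Z\bigl(\tfrac12-2\omega^2-6\eta\bigr).\tag{6}$$

*Upper bound for $S$.* Fix the $c$th group of $Y$. For all $y$ in this group, the horizontal section of $\mathcal B$ is the same interval $[x_1,x_2]$. Put
$$P(y)=\int_{x_1}^{x_2}U_x\,dx=U(x_2,y)-U(x_1,y).$$
Then $0\le P\le(2m+1)\lambda$, and $P$ varies by at most $\lambda$ on the group. The function $\alpha-(1-w'_c)$ has mean zero on the group and absolute value at most $\frac12$. Since $w'_c\ge\omega-e_c$, integration over the group gives
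$$\int\alpha P\ \le\ (1-w'_c)\int P+\frac{\lambda^2}2\ \le\ (1-\omega)\int P+e_c(2m+1)\lambda^2+\frac{\lambda^2}2 .$$
Sum this over $c$, and treat $\beta U_y$ symmetrically. We obtain
$$S\ \le\ (1-\omega)\iint_{\mathcal B}(U_x+U_y)+3\eta Z .\tag{7}$$

*Integration along diagonals.* The band $\mathcal B$ lies in the strip $|x-y|\le(m+1)\lambda$. Along a line $y=x+h$, the function $U_x+U_y$ is the derivative of $U(x,x+h)$. Its integral along the line is therefore at most $\operatorname{LCS}(X,Y)$. Thus
$$\iint_{\mathcal B}(U_x+U_y)\ \le\ (2m+2)\lambda\operatorname{LCS}(X,Y)\ \le\ Z\Bigl(\frac{\operatorname{LCS}(X,Y)}{\Lambda}+\delta\Bigr).\tag{8}$$

Inequalities (6)–(8) give
$$(1-\omega)\,\frac{\operatorname{LCS}(X,Y)}{\Lambda}\ \ge\ \tfrac12-2\omega^2-10\eta .$$
Now use (1) and $10/(1-\omega)<12$. ∎

## 5 From low entropy to long common subsequences

Proposition 4.1 needs a common scale and nearly constant statistics. We obtain both from a short description of each block.

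### 5.1 Block types

Let $\ell$ be a positive multiple of $m^2$. Consider the scales
$$s_j=\delta\ell\,(1+\delta)^{-j}\qquad(0\le j\le j_*),$$
where $j_*$ is the least index with $s_{j_*}\le\delta$. Since $\log(1+\delta)\ge\delta/2$, we have $j_*\le2m\log\ell+1$. Cut each block $u\in\{0,1\}^\ell$ into $m^2$ *pieces* of length $\delta^2\ell$.

**Definition 5.1 (Type).** The type of $u$ consists of the integers $\lfloor m\,w(u,s_j)\rfloor$ for $0\le j\le j_*$, together with the integers $\lfloor m\,\rho(u')\rfloor$ for the successive pieces $u'$ of $u$.

If two blocks have the same type, their oscillations at each $s_j$ differ by at most $\delta$. So do the densities of corresponding pieces, and hence the densities of the blocks.

**Lemma 5.2 (Types have low entropy).** If $\ell\le n$ and $n$ is sufficiently large in terms of $m$, there are at most $(\log n)^{2m}$ types.

*Proof.* By Lemma 3.1, the first part of the type is a monotone sequence with values in $\{0,\dots,m\}$. It is determined by specifying, for each $i\in\{1,\dots,m\}$, how many of its terms are at least $i$. This gives at most $(j_*+2)^m$ possibilities. The second part has at most $(m+1)^{m^2}$ possibilities. ∎

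A word that oscillates very slowly may never reach the value $\omega$ on this range of scales. The next lemma shows that such a word is easy to match directly. Let $\theta(u)$ be the average of $\max\{\rho(u'),1-\rho(u')\}$ over the pieces $u'$ of $u$.

**Lemma 5.3 (Majority letters).**

1. If $u$ and $v$ have the same type, then $\operatorname{LCS}(u,v)\ge(\theta(u)-\delta)\ell$.
2. Every block satisfies $2w(u,s_0)\ge1-\theta(u)-\delta$.

*Proof.* For the first assertion, match the majority letter of each piece of $u$ with its occurrences in the corresponding piece of $v$.

For the second, a piece has length $\delta s_0$, so $u^+_{s_0}$ varies by at most $\delta$ on it. For any constant $z\in[0,1]$, the mean of $|u-z|$ on a piece $u'$ is
$$\rho(u')(1-z)+(1-\rho(u'))z\ \ge\ \min\{\rho(u'),1-\rho(u')\}.$$
The mean of $|u-u^+_{s_0}|$ on the piece is therefore at least this minimum less $\delta$. Average over the pieces. ∎

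### 5.2 Words with the same types

**Proposition 5.4 (Transfer within a window).** Let $X,Y$ have length $\Lambda$ and be cut into $m^2$ groups of blocks as in Section 4. Suppose that corresponding blocks have the same type. Let $\mu_c$ be the empirical distribution of types in group $c$, and let $\mu$ be the distribution in the whole word. Put
$$\Delta=m^{-2}\sum_c\|\mu_c-\mu\|_1 .$$
Then
$$\operatorname{LCS}(X,Y)\ge(\gamma-24\delta-12\Delta)\Lambda .$$

*Proof.* If the average of $\theta(u)$ over the blocks of $X$ is at least $\gamma$, apply Lemma 5.3(1) to each pair of corresponding blocks and concatenate the matches.

Suppose that this average is less than $\gamma$. Let $\bar w(s)$ be the average of $w(u,s)$ over the blocks of $X$. Lemmas 5.3(2) and 3.1(3) give
$$\bar w(s_0)\ge\frac{1-\gamma-\delta}{2}>\omega,\qquad \bar w(s_{j_*})\le\frac\delta2<\omega .$$
Let $j$ be the largest index with $\bar w(s_j)\ge\omega$, and put $s=s_j$. Then $s\le\delta\ell$. By Lemma 3.1(2),
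$$\omega\le\bar w(s)\le(1+\delta)^2\,\bar w(s_{j+1})\le\omega+\delta .$$

Let $f$ be either of the functions $\rho(\cdot)$ and $w(\cdot,s)$ on blocks. For a type $\tau$, let $\tilde f(\tau)\in[0,1]$ be the minimum of $f$ over all blocks of that type. Every block of type $\tau$ has its value of $f$ in $[\tilde f(\tau),\tilde f(\tau)+\delta]$.

It follows that the average of $f$ on group $c$ of either word differs from its average on $X$ by at most
$$e_c=\delta+\|\mu_c-\mu\|_1 .$$
Apply Proposition 4.1 with $\bar\rho=\rho(X)$ and $\bar w=\bar w(s)$. Here $\eta=2\delta+\Delta$. ∎

### 5.3 The threshold

*Proof of Theorem 1.2.* Fix an integer $m\ge\max\{100,37/\varepsilon\}$. For large $n$, put
$$T=(\log n)^{2m},\qquad r=\lceil2m^2\log T\rceil,\qquad N=m^{2r},\qquad \ell=m^2\Bigl\lfloor\frac{n}{m^2N}\Bigr\rfloor .$$
Then
$$N\le m^2(\log n)^{8m^3\log m},\qquad N\ell\ge n-m^2N=n-o(n).$$

Cut the first $N\ell$ letters of each word into $N$ blocks of length $\ell$. Place two words in the same class when their sequences of block types agree. By Lemma 5.2, the number of classes is at most
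$$T^N\le\exp(\log^An),\qquad A=9m^3\log m,$$
for all sufficiently large $n$.

Let $X,Y$ be in the same class. Apply Lemma 2.2 to their common sequence of types, with $Q=m^2$. It gives a level $d$ at which the average of $\|\mu_K-\mu_{\widehat K}\|_1$ is at most $\delta$.

Treat each level-$(d+1)$ interval as a window whose groups are its $m^2$ children. The quantity $\Delta$ of Proposition 5.4 then has average at most $\delta$ over the windows. The windows are disjoint and have equal length, so their common subsequences concatenate to give
$$\operatorname{LCS}(X,Y)\ge(\gamma-36\delta)N\ell\ge(\gamma-37\delta)n\ge(\gamma-\varepsilon)n .$$

Finally, let $p>1-\gamma$ and choose $\varepsilon<p-(1-\gamma)$. For large $n$, we have $(\gamma-\varepsilon)n\ge n-\lfloor pn\rfloor$. A code correcting $\lfloor pn\rfloor$ deletions thus has at most one word in each class, and its rate tends to zero. Hence $p_2\le1-\gamma=2\sqrt3-3$. ∎

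## 6 Larger alphabets and random sources

### 6.1 Two consequences of the partition

*Proof of Corollary 1.3.* The two most frequent letters of a word in $[q]^n$ occupy at least $n'=\lceil2n/q\rceil$ positions. Record this pair of letters. Also record the class, under Theorem 1.2, of the binary word formed by their first $n'$ occurrences.

There are at most $q^2\exp(\log^An)$ possible records. Two words with the same record have a common subsequence of length at least $(\gamma-\varepsilon)2n/q$. As in the proof of Theorem 1.2, this gives $p_q\le1-2\gamma/q$. ∎

*Proof of Corollary 1.4.* Suppose that the classes have probabilities $\pi_1,\dots,\pi_M$. Two independent samples lie in the same class with probability $\sum_i\pi_i^2\ge1/M$. ∎

### 6.2 Ergodic sources

Let $\nu$ be a shift-invariant ergodic probability measure on $\{0,1\}^{\mathbb Z}$, and put $\bar\rho=\nu(Z_1=1)$. For $Z$ drawn from $\nu$, define $Z_s^+$ as in Section 3, but without periodic extension. Put
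$$W(s)=\tfrac12\,\mathbb E\int_0^1|Z(x)-Z_s^+(x)|\,dx .$$

**Lemma 6.1 (Limiting statistics).** If $\max\{\bar\rho,1-\bar\rho\}\le\gamma$, there is an $s>0$ with the following property. Almost surely, for every fixed integer $c\ge0$, the block $u=Z_{c\ell+1}\cdots Z_{(c+1)\ell}$ satisfies
$$\rho(u)\to\bar\rho,\qquad w(u,s)\to\omega\qquad\text{as }\ell\to\infty .$$

*Proof.* Put $C(h)=\mathbb E\int_0^1|Z(x)-Z(x+h)|\,dx$. As in (3),
$$W(s)=\tfrac12\int_0^\infty e^{-t}\,C(st)\,dt .$$
The function $C$ is bounded and continuous, and $C(0)=0$. By the ergodic theorem, its Cesàro means converge to $2\bar\rho(1-\bar\rho)$. Thus $W$ is continuous and tends to $0$ as $s\to0$. As $s\to\infty$, it tends to
$$\bar\rho(1-\bar\rho)\ge\gamma(1-\gamma)>\omega .$$
Choose $s$ with $W(s)=\omega$.

At distance $h$ from the right end of a block, the periodic and nonperiodic forward averages differ by at most $e^{-h/s}$. Hence $w(u,s)$ differs by at most $s/\ell$ from the mean of $\frac12|Z-Z_s^+|$ on that block. Birkhoff's theorem, applied to the prefixes of lengths $c\ell$ and $(c+1)\ell$, now gives both limits. ∎

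*Proof of Theorem 1.5.* Fix $\nu$ and $m$, and let $\Lambda=m^2\ell$. We consider two kinds of pairs $X,Y$: the length-$\Lambda$ prefixes of two independent samples, and the first two consecutive length-$\Lambda$ intervals of one sample. We claim that in either case, almost surely,
$$\operatorname{LCS}(X,Y)\ge(\gamma-24\delta)\Lambda\qquad\text{for all sufficiently large }\ell.\tag{9}$$

If one letter has probability greater than $\gamma$, match its occurrences and use Birkhoff's theorem. Otherwise, take $s$ from Lemma 6.1. For large $\ell$, Proposition 4.1 applies with $\lambda=\ell$, $\bar w=\omega$, and $e_c=\delta$. This proves (9).

For the first assertion of the theorem, round $n$ down to a multiple of $m^2$, apply (9), and let $m\to\infty$.

For the second, suppose that arbitrarily long binary words contain no pair of intervals of the stated kind. By compactness, the bi-infinite words with no such pair form a nonempty closed shift-invariant set. This set carries an ergodic probability measure. For $m\ge\max\{100,24/\varepsilon\}$, inequality (9) produces such a pair in almost every sample, a contradiction. ∎

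## 7 Consequences and open directions

The binary zero-rate threshold now satisfies
$$\sqrt2-1\ \le\ p_2\ \le\ 2\sqrt3-3 .$$
Its exact value remains open. For large alphabets, $q(1-p_q)$ lies between $8-4\sqrt3$ and $2$, and its asymptotic behavior is also unknown.

The proof uses one scale in each window, and weights that are bilinear in the two averages. Other nonnegative divergence-free weights can be tested against the table in the same way. Weights that are nonlinear, or that combine several scales, may narrow the remaining gap.

The size of the exceptional codes is a separate question. The family of Bukh and Ma contains on the order of $\log n$ words with pairwise LCS close to $n/2$, whereas Theorem 1.2 requires a quasipolynomial number of words. We do not know whether a polylogarithmic number of words already forces a common subsequence of length $(\gamma-\varepsilon)n$.
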